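\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\kk}{\Bbbk}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\cHom}{\mathcal{H}\mathit{om}}
\newcommand{\cEnd}{\mathcal{E}\mathit{nd}}
\newcommand{\cExt}{\mathcal{E}\mathit{xt}}
\DeclareMathOperator{\Hom}{Hom}
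\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\id}{id}

\title{Commutative resolutions of irrational singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every separated scheme of finite type over a field of characteristic~$0$ has a categorical resolution by the derived category of one smooth rational variety, whose dimension is bounded in terms of the embedding dimension of the scheme alone. For a subscheme of a smooth quasiprojective $n$-fold, dimension $7n-5$ always suffices and dimension $2n$ may be necessary. For complete intersections of codimension~$c$ we find the optimal bound, which is $n+c$.
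\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

If a variety $Y$ has rational singularities, its derived category $\bD(Y)$ embeds into the derived category of any desingularization. For other singularities the pullback functor is not fully faithful. Kuznetsov and Lunts~\cite{KL} repaired this by passing to noncommutative geometry: they embedded $\bD(Y)$ into a category glued from the derived categories of several smooth varieties. The number of pieces grows with the length of the desingularization process and with the multiplicities met along the way. It is unbounded already for finite subschemes of a line.

The aim of this paper is to show that one smooth variety is always enough, and that its dimension can be bounded independently of all these data. Only the dimensions of the Zariski tangent spaces of $Y$ matter.

We work over a field $\kk$ of characteristic~$0$. All schemes are separated and of finite type over~$\kk$, and a variety is an integral scheme. We write $\bD(Y)$ for the unbounded derived category of quasicoherent sheaves.

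\begin{defi}[{cf.\ \cite[Def.~1.3]{KL}}]\label{d-res}
A {\sf categorical resolution} of $Y$ consists of a smooth cocomplete compactly generated triangulated category $\cT$ and a functor $\pi^*:\bD(Y)\to\cT$ with a right adjoint $\pi_*$, such that
\begin{enumerate}
\item the unit $\id\to\pi_*\pi^*$ is an isomorphism;
\item $\pi^*$ and $\pi_*$ commute with direct sums;
\item $\pi_*$ takes compact objects to $\bD^b(\coh Y)$.
\end{enumerate}
We call it a {\sf commutative resolution of dimension $m$} if $\cT=\bD(X)$ for a smooth variety $X$ of dimension~$m$ and $\pi^*$ is given by a Fourier--Mukai kernel in $\bD(Y\times X)$.
\end{defi}

By \cite[Thm.~1.4]{KL}, every $Y$ has a categorical resolution which is {\sf strongly geometric}, that is, has a semiorthogonal decomposition into derived categories of smooth varieties. It is proper if $Y$ is proper. A commutative resolution is a strongly geometric resolution with a single component. Let us call the maximal dimension of a Zariski tangent space at a closed point of $Y$ the {\sf embedding dimension} of~$Y$. Our main result is the following.

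\begin{theo}\label{main}
Let $Y$ be a separated scheme of finite type over $\kk$, of dimension $d$ and embedding dimension~$e$. Then $Y$ has a commutative resolution $\bD(X)$, where $X$ is a smooth quasiprojective rational variety with
\begin{equation*}
\dim X\le 14e+2+7d(d+3).
\end{equation*}
If $Y$ is quasiprojective, one can achieve $\dim X\le 14e+2$. If $Y$ is proper, then $X$ is projective.
\end{theo}

Since $d\le e$, both bounds depend on $e$ only. The theorem is deduced from a more precise statement about subschemes of a smooth variety.

\begin{theo}\label{emb}
Let $M$ be a smooth quasiprojective variety of dimension $n$, and let $Y\subsetneq M$ be a nonempty closed subscheme. Let $p\le n$ be the maximum of the projective dimensions of the modules $\cO_{Y,y}$ over $\cO_{M,y}$. Then $Y$ has an $M$-linear commutative resolution $\bD(X)$ of dimension $n+6p-5$, where $X$ is projective over $M$ and birational to $M\times\PP^{6p-5}$.
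\end{theo}

For instance, a finite-dimensional commutative algebra with $n\ge1$ generators, however long it is, equals $\RHom(F,F)$ for a perfect complex $F$ on a smooth projective rational variety of dimension $7n-5$.

Linear growth in $n$ cannot be avoided. For complete intersections we find the exact bound.

\begin{theo}\label{sharp}
Let $1\le c\le n$.
\begin{enumerate}
\item If $Y$ is the zero scheme of a regular section of a vector bundle of rank $c$ on a smooth quasiprojective $n$-fold $M$, then $Y$ has a commutative resolution $\bD(X)$ of dimension $n+c$, with $X$ projective over~$M$.
\item Every commutative resolution of the complete intersection
\begin{equation*}
\PP^{n-c}\times\Spec\kk[x_1,\dots,x_c]/(x_1^{2c},\dots,x_c^{2c})\ \subset\ \PP^{n-c}\times\PP^c
\end{equation*}
has dimension at least $n+c$.
\end{enumerate}
\end{theo}

The case $c=n$ shows that there is no bound in terms of $\dim Y$, and that the bound of Theorem~\ref{main} for quasiprojective schemes is optimal up to a constant factor. The bound one would most like to have in Theorem~\ref{emb} is $n+p$. We prove it for $p=1$ and for the schemes of Theorem~\ref{sharp}(1), and we show that nothing smaller can hold. For general $Y$ we have not been able to close the gap between $n+p$ and $n+6p-5$.

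Let us outline the construction. We look for a perfect complex $F$ on a smooth variety over $M$ whose derived endomorphism algebra relative to $M$ is~$\cO_Y$. First we blow up $M$ so that the preimage of $Y$ becomes a divisor~$H$. The derived pullback of $\cO_Y$ then has at most $p$ nonzero cohomology sheaves, and the top one is~$\cO_H$. We apply the Auslander construction to its filtration by \emph{cohomological degree}, rather than by powers of a nilpotent ideal. This gives a category glued from $p$ copies of $\Perf(H)$, whatever the multiplicities of $Y$ are.

Next we replace the copies of $\Perf(H)$, one at a time, by derived categories of smooth varieties. Each replacement uses a family of chains of rational curves and costs one dimension. The multiplicities of $H$ affect only the lengths of the chains.

It remains to merge the $p$ smooth components. We show that merging two components costs five dimensions, regardless of the rank and the amplitude of the gluing complex. The rank is absorbed by a Bertini argument, and the amplitude by the braid group action on the derived category of an auxiliary surface. The total dimension is $n+p+5(p-1)$.

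A scheme which is not quasiprojective need not embed into a smooth variety. To treat it we prove a version of Chow's lemma in which the derived pushforward of the structure sheaf is the structure sheaf (Proposition~\ref{chow}).

\bigskip

We end with the relation to earlier work. The closest result is due to Orlov. He proved that a gluing of derived categories of smooth projective varieties embeds into the derived category of a smooth projective variety. Combining this with~\cite{KL}, he embedded $\Perf(Y)$ into such a category for every \emph{proper} $Y$, see~\cite[Cor.~4.16]{O16}. Finite-dimensional algebras and DG-algebras are treated in~\cite{O15,O16,O20}. The dimensions obtained there depend on the number of components and on the ranks of the bundles representing the gluing data. What is new in Theorem~\ref{main} is the uniform bound and the absence of a properness assumption. The idea of realizing a gluing on a projective bundle is Orlov's. Realizations of algebras on surfaces were studied in~\cite{BR}.

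The Auslander construction enters the subject in~\cite[\S5]{KL}; filtered and DG versions appear in~\cite{E,O20,DD}. Lemma~\ref{divisor} is a relative form of the link between $\kk[x]/x^r$ and chains of rational curves, see~\cite{HP}. The truncation argument in Proposition~\ref{removediv} goes back to~\cite[Lemma~3.1]{Br}, and Theorem~\ref{sharp}(1) uses the Cayley trick as in~\cite{O06}. Lower bounds for dimensions of categories were obtained from families of modules in~\cite{Op} and from cohomology operators in~\cite{BIKO}. The proof of Theorem~\ref{sharp}(2) combines these two ideas.

Finally, the resolution of~\cite{KL} is birational in a categorical sense when $Y$ is generically reduced. Ours is not; birationality is not part of Definition~\ref{d-res}.

\section{Preliminaries on linear categories}

All pullbacks, pushforwards and tensor products are derived. Triangulated categories are enhanced, and we regard them as stable $\infty$-categories. General references are~\cite{Lu,BFN,P}.

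\subsection{Linear categories and algebras}\label{ss-lin}

An {\sf $X$-linear category} is a small idempotent complete stable category with an action of $\Perf(X)$. Any two of its objects have a complex $\cHom_X(P,P')\in\bD(X)$, characterized by
\begin{equation*}
\Hom(G,\cHom_X(P,P'))=\Hom(G\otimes P,P'),\qquad G\in\Perf(X).
\end{equation*}
A morphism $f:X\to S$ makes such a category $S$-linear, with $\cHom_S=f_*\cHom_X$. An {\sf embedding} is a fully faithful linear functor. It preserves these complexes. The subcategory {\sf generated} by some objects is the smallest thick $X$-linear subcategory containing them.

An {\sf algebra on $X$} is an associative algebra $\Lambda$ in $\bD(X)$. We denote by $\bD(X,\Lambda)$ the category of right modules and by $\Perf(X,\Lambda)$ its subcategory of compact objects. We use two standard facts of Morita theory.

\smallskip
(M1) If $\Lambda=\cEnd_X(P)$, then $-\otimes_\Lambda P$ identifies $\Perf(X,\Lambda)$ with the subcategory generated by~$P$. If $P$ is a perfect complex on a scheme $X'$ over $X$, this functor extends to a functor $\bD(X,\Lambda)\to\bD(X')$ with right adjoint $\cHom_X(P,-)$. Both functors commute with direct sums, and the unit of the adjunction is an isomorphism.

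\smallskip
(M2) If $\cHom_X(P_+,P_-)=0$, then $\cEnd_X(P_-\oplus P_+)$ is the triangular algebra determined by the algebras $\cEnd_X(P_\pm)$ and the bimodule $\cHom_X(P_-,P_+)$. Any two algebras and any bimodule arise in this way.

\smallskip
For a closed subscheme $Z\subset X$ we write $\cEnd_X(P)=\cO_Z$ if there is an isomorphism of complexes taking the identity of $P$ to~$1$. It is then automatically an isomorphism of algebras.

\begin{lemma}\label{endres}
Let $Y\subset M$ be a closed subscheme, $f:X\to M$ a proper morphism from a smooth variety, and $F\in\Perf(X)$ an object with $\cEnd_M(F)=\cO_Y$. Then $\bD(X)$ is an $M$-linear commutative resolution of~$Y$.
\end{lemma}
\begin{proof}
We have $\bD(Y)=\bD(M,\cO_Y)$. Put $\pi^*=-\otimes_{\cO_Y}F$ and $\pi_*=f_*(F^\vee\otimes-)$. The first two conditions of Definition~\ref{d-res} hold by~(M1), and the third holds because $f$ is proper. The functor $\pi^*$ is enhanced and commutes with direct sums, so it has a kernel by~\cite[Thm.~8.9]{T}.
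\end{proof}

\subsection{Rational fibrations and chains}

\begin{defi}
A {\sf rational fibration of height $h$} is a projective morphism $f:X'\to X$ of smooth quasiprojective varieties such that $f_*\cO_{X'}=\cO_X$ and $X'$ is birational over $X$ to $X\times\PP^h$.
\end{defi}

Rational fibrations can be composed, and their heights add. By~\cite{Hi}, a projective birational morphism of smooth quasiprojective varieties is a rational fibration of height~$0$.

\begin{defi}
Let $X$ be a smooth quasiprojective variety. A {\sf chain of length $r$ on $X$} is an $X$-linear category generated by objects $P_1,\dots,P_r$ such that all complexes $\cHom_X(P_i,P_j)$ are perfect and vanish for $i>j$. The object $P_i$ is {\sf exceptional} if $\cEnd_X(P_i)=\cO_X$. It is {\sf divisorial} if $\cEnd_X(P_i)=\cO_H$ for an effective divisor~$H$.
\end{defi}

A chain consisting of one exceptional object is $\Perf(X)$. In general a chain has the form $\Perf(X,\Lambda)$ with $\Lambda=\cEnd_X(\oplus P_i)$. For a rational fibration $f:X'\to X$ it embeds into the chain $\Perf(X',f^*\Lambda)$ by the projection formula. This pullback preserves exceptional objects. It also preserves divisorial ones, since $f^*\cO_H=\cO_{f^{-1}(H)}$ for dominant~$f$.

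\begin{lemma}\label{rotate}
Let $(P_1,\dots,P_r)$ be a chain with $P_1$ exceptional. Then the same category is also a chain $(P'_2,\dots,P'_r,P_1)$ with $\cEnd_X(P'_i)\cong\cEnd_X(P_i)$.
\end{lemma}
\begin{proof}
Put $P'_i=\Cone(\cHom_X(P_1,P_i)\otimes P_1\to P_i)$. Then $\cHom_X(P_1,P'_i)=0$. Since also $\cHom_X(P_i,P_1)=0$, we get
$\cHom_X(P'_i,P'_j)\cong\cHom_X(P_i,P'_j)\cong\cHom_X(P_i,P_j)$ for $i,j\ge2$, compatibly with the identities.
\end{proof}

\subsection{Regluing}

Let $(P_1,\dots,P_r)$ be a chain on $X$, and let $1\le s\le r$. Put
\begin{equation*}
P_-=\bigoplus_{i\le s}P_i,\qquad P_+=\bigoplus_{i>s}P_i,\qquad
\Lambda_\pm=\cEnd_X(P_\pm),\qquad N=\cHom_X(P_-,P_+).
\end{equation*}
The next lemma is a variant of the regluing of~\cite[\S4.6]{KL}.

\begin{lemma}\label{reglue}
Let $f:X'\to X$ be a rational fibration, and let $Q\in\Perf(X')$ satisfy $\cEnd_X(Q)\cong\Lambda_-$. Let $N'$ be a left $f^*\Lambda_+$-module, perfect over $\cO_{X'}$, such that $\cHom_X(Q,N')\cong N$ as $\Lambda_+$-$\Lambda_-$-bimodules. Then our chain embeds into a chain $(P',P'_{s+1},\dots,P'_r)$ on $X'$ in which $P'$ is exceptional and $\cEnd_{X'}(P'_i)\cong f^*\cEnd_X(P_i)$.
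\end{lemma}
\begin{proof}
By (M2) there is an $X'$-linear category generated by objects $P'$ and $P'_+$, with endomorphism algebras $\cO_{X'}$ and $f^*\Lambda_+$, such that $\cHom_{X'}(P',P'_+)=N'$ and $\cHom_{X'}(P'_+,P')=0$. The decomposition of $P_+$ induces one of $P'_+$, and this gives a chain of the stated form. We have
\begin{equation*}
\cEnd_X(Q\otimes P')\cong\Lambda_-,\qquad
\cEnd_X(P'_+)=f_*f^*\Lambda_+\cong\Lambda_+,\qquad
\cHom_X(Q\otimes P',P'_+)\cong N.
\end{equation*}
By (M2), the objects $(Q\otimes P')\oplus P'_+$ and $P_-\oplus P_+$ have isomorphic endomorphism algebras over~$X$. Now apply~(M1).
\end{proof}

By (M1), the module $N\otimes_{\Lambda_-}Q$ has all the properties required of $N'$, except possibly perfectness.

\section{The gluing in bounded dimension}

Given a perfect complex $G$ on $X$, we look for a rational fibration carrying a pair of objects, exceptional over $X$, whose complex of morphisms is~$G$. The height must be independent of~$G$.

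\subsection{Two-term complexes}

\begin{lemma}\label{twoterm}
Let $W^\bullet=(W^0\to W^1)$ be a complex of vector bundles on a smooth quasiprojective variety~$S$. There are a rational fibration $g:S'\to S$ of height $3$ and a line bundle $L$ on $S'$ with $g_*L\cong W^\bullet$ and $g_*L^{-1}=0$.
\end{lemma}
\begin{proof}
Adding an acyclic complex, we may assume $W^1\ne0$. On $S\times\PP^2$ consider the vector bundle
\begin{equation*}
V=\Ker\big((W^0\boxtimes\cO)\oplus(W^1\boxtimes\cO(-1)^{\oplus3})\longrightarrow W^1\boxtimes\cO\big),
\end{equation*}
where the second component of the map is the surjection given by the coordinates. The pushforward of $V$ to $S$ is $W^\bullet$. The bundle $V$ is an extension of $W^0\boxtimes\cO$ by $W^1\boxtimes\Omega^1$, so its rank $r$ is at least~$2$. The bundles $\cO(2)$ and $\Omega^1(2)$ on $\PP^2$ are globally generated and have no higher cohomology. Hence $V\otimes(A\boxtimes\cO(2))$ is globally generated for a sufficiently ample line bundle $A$ on~$S$.

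Let $\PP(V)$ be the bundle of one-dimensional quotients of $V$, and let $L$ be the tautological quotient. The line bundle $\cL=L\otimes(A\boxtimes\cO(2))$ is globally generated. Let $S'\subset\PP(V)$ be the zero scheme of $r-2$ general sections of~$\cL$. By Bertini's theorem it is smooth, and $\cO_{S'}$ has a Koszul resolution by sums of the bundles $\cL^{-j}$, $0\le j\le r-2$.

The bundles $L^{-1},\dots,L^{1-r}$ are acyclic on the fibers of $\PP(V)\to S\times\PP^2$. So the pushforwards of $\cO_{S'}$ and $L^{-1}|_{S'}$ to $S\times\PP^2$ are $\cO$ and~$0$. In particular $S'$ is connected and surjects onto $S\times\PP^2$. Its generic fiber is a line, so $S'\to S$ is a rational fibration of height~$3$.

In the Koszul resolution of $L|_{S'}$, the terms with $j\ge2$ are acyclic on the fibers of $\PP(V)$. The term with $j=1$ is a sum of copies of $A^{-1}\boxtimes\cO(-2)$, which is acyclic on~$\PP^2$. Only the term with $j=0$ contributes to $g_*L$, and it gives~$W^\bullet$.
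\end{proof}

\subsection{An auxiliary surface}

The following surface lets us encode a long complex in a single sheaf.

\begin{prop}\label{surface}
For every $\ell\ge1$ there exist a smooth projective rational surface $T$, an exceptional object $Q\in\Perf(T)$, coherent sheaves $U_0,\dots,U_\ell$ and $V_0,\dots,V_{\ell-1}$ of local projective dimension at most~$1$, and morphisms
\begin{equation*}
u_a:V_a\to U_a,\qquad v_a:V_a\to U_{a+1}[1],
\end{equation*}
such that $\RHom(Q,U_a)\cong\kk[-a]$, and $\RHom(Q,-)$ takes all $u_a$ and $v_a$ to isomorphisms.
\end{prop}
\begin{proof}
Blow up a $\kk$-point of $\PP^2$, then a general $\kk$-point of the exceptional curve, and so on, $2\ell+2$ times in all. The resulting surface $T$ contains a chain of $(-2)$-curves $\Gamma_0,\dots,\Gamma_{2\ell}$. Their classes are $E_i-E_{i+1}$, where the $E_i$ are the total transforms of the exceptional curves. Hence there are line bundles with any prescribed degrees on the~$\Gamma_i$.

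Put $S_i=\cO_{\Gamma_i}(-1)$. Let $Q_0$ be a line bundle of degree $1$ on the curves with even index and of degree $-1$ on the others. Then
\begin{equation}\label{q0}
\RHom(Q_0,S_{2a})=\kk[-1],\qquad \RHom(Q_0,S_{2a+1})=\kk.
\end{equation}
For $|i-j|=1$ we have $\RHom(S_i,S_j)=\kk[-1]$. Consider nonzero morphisms
\begin{equation}\label{zigzag}
S_{2a+1}\to S_{2a}[1],\qquad S_{2a+1}\to S_{2a+2}[1].
\end{equation}
Each of the corresponding extensions, tensored with $Q_0^{-1}$, is a line bundle of bidegree $(0,-1)$ on a union of two lines. Such a bundle has no cohomology. Therefore $\RHom(Q_0,-)$ takes the morphisms~\eqref{zigzag} to isomorphisms.

We now apply an autoequivalence which shifts different parts of the chain by different amounts. The $S_i$ are spherical. By~\cite{ST}, the twists $\sT_i(F)=\Cone(\RHom(S_i,F)\otimes S_i\to F)$ are autoequivalences with the following properties:
\begin{itemize}
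\item $\sT_iS_i\cong S_i[-1]$;
\item if $|i-j|>1$, then $\sT_iS_j\cong S_j$ and $\sT_i\sT_j\cong\sT_j\sT_i$;
\item if $|i-j|=1$, then $\sT_iS_j$ is an extension of $S_i$ by $S_j$, and $\sT_i\sT_jS_i\cong S_j$.
\end{itemize}
Let $\cS_j$ be the class of sheaves which are iterated extensions of $S_0,\dots,S_j$. They have local projective dimension at most~$1$. Put $\gamma_j=\sT_0\sT_1\cdots\sT_j$ and $\theta_j=\gamma_j\gamma_{j-1}\cdots\gamma_0$, with $\gamma_{-1}=\id$. We claim that
\begin{equation}\label{half}
\theta_jS_i\cong S_{j-i}[-1]\ \ (i\le j),\qquad
\theta_jS_{j+1}\in\cS_{j+1},\qquad
\theta_jS_i\cong S_i\ \ (i>j+1).
\end{equation}
The last assertion is clear. For the second, $\theta_jS_{j+1}\cong\gamma_jS_{j+1}=\gamma_{j-1}\sT_jS_{j+1}$ is an extension of $\gamma_{j-1}S_j$ by $S_{j+1}$, and induction on $j$ applies. For $i<j$ we have $\gamma_jS_i\cong S_{i+1}$, so in this range the first assertion also follows by induction. Finally,
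\begin{equation*}
\theta_jS_j\cong\gamma_j\gamma_{j-1}S_j\cong\gamma_{j-1}\gamma_{j-2}\sT_j\sT_{j-1}S_j
\cong\gamma_{j-1}\gamma_{j-2}S_{j-1}\cong\dots\cong\gamma_0S_0\cong S_0[-1].
\end{equation*}
This proves~\eqref{half}. In particular $\theta_j(\cS_j)\subset\cS_j[-1]$.

Put $\theta=\theta_{2\ell}\cdots\theta_2\theta_0$ and apply its factors to $S_i$ in turn. The factors $\theta_j$ with $j<i$ leave the object in $\cS_i$. Each factor with $j\ge i$ takes it to a sheaf of $\cS_j$ with one more shift by $[-1]$. Hence
\begin{equation*}
U_a=\theta S_{2a}[\ell+1-a]\qquad\text{and}\qquad V_a=\theta S_{2a+1}[\ell-a]
\end{equation*}
belong to $\cS_{2\ell}$. Let $Q=\theta Q_0[\ell]$, and let $u_a$ and $v_a$ be the images of the morphisms~\eqref{zigzag} under $\theta[\ell-a]$. Then $Q$ is exceptional, and $\RHom(Q,-)$ inverts $u_a$ and $v_a$. By~\eqref{q0} we have $\RHom(Q,U_a)=\kk[-a]$.
\end{proof}

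\subsection{Arbitrary complexes}

\begin{theo}\label{pair}
Let $X$ be a smooth quasiprojective variety and $G\in\Perf(X)$. There are a rational fibration $X'\to X$ of height $5$ and objects $Q_1,Q_2\in\Perf(X')$ such that
\begin{equation*}
\cEnd_X(Q_1)=\cEnd_X(Q_2)=\cO_X,\qquad \cHom_X(Q_2,Q_1)=0,\qquad \cHom_X(Q_1,Q_2)\cong G.
\end{equation*}
\end{theo}
\begin{proof}
After a shift, $G$ is a complex of vector bundles $G^0\to\dots\to G^\ell$. By the projection formula we may replace $X$ with a smooth projective birational modification and $G$ with its pullback. The generic kernels of the differentials give rational sections of Grassmann bundles. Resolving their indeterminacies, we may assume that each kernel $Z_a\subset G^a$ is a subbundle. Put $B_a=G^a/Z_a$. There is an exact sequence of complexes
\begin{equation}\label{zb}
0\to\bigoplus_{a=0}^\ell Z_a[-a]\to G\to\bigoplus_{a=0}^{\ell-1}B_a[-a]\to0.
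\end{equation}
The preimage of $B_a[-a]$ in $G$ is the direct sum of the complex $G^a\to Z_{a+1}$ and the remaining $Z_b[-b]$. So on $B_a[-a]$ the connecting morphism of~\eqref{zb} has only two components. Up to shift they are morphisms $\alpha_a:B_a\to Z_a[1]$ and $\beta_a:B_a\to Z_{a+1}$.

Take the data of Proposition~\ref{surface}. The morphisms $\alpha_a\boxtimes u_a$ and $\beta_a\boxtimes v_a$ all have degree~$1$. Together they define an extension of sheaves on $X\times T$,
\begin{equation*}
0\to\bigoplus_a Z_a\boxtimes U_a\to W\to\bigoplus_a B_a\boxtimes V_a\to0.
\end{equation*}
Apply $\cHom_X(\cO_X\boxtimes Q,-)$ to it. We get a triangle with the same outer terms as~\eqref{zb}. The components of its connecting morphism are nonzero scalar multiples of the $\alpha_a$ and~$\beta_a$. They link the summands in the order $Z_0,B_0,Z_1,B_1,\dots$, so the scalars can be removed by rescaling the summands one after another. Thus $\cHom_X(\cO_X\boxtimes Q,W)\cong G$.

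The sheaf $W$ has local projective dimension at most $1$, so $W[-1]$ is isomorphic to a complex of vector bundles $W^0\to W^1$. Lemma~\ref{twoterm} gives a rational fibration $g:X'\to X\times T$ of height $3$ and a line bundle $L$ with $g_*L\cong W[-1]$ and $g_*L^{-1}=0$. Put $Q_1=g^*(\cO_X\boxtimes Q)$ and $Q_2=L[1]$. All the assertions follow from the projection formula, since $Q$ and $\cO_T$ are exceptional.
\end{proof}

\begin{cor}\label{merge}
A chain of $r$ exceptional objects on $X$ embeds into $\Perf(X')$ for a rational fibration $X'\to X$ of height $5(r-1)$.
\end{cor}
\begin{proof}
We use induction on $r$; the case $r=1$ is trivial. Use the notation of Lemma~\ref{reglue} with $s=2$. Apply Theorem~\ref{pair} to $G=\cHom_X(P_1,P_2)$ and put $Q=Q_1\oplus Q_2$. Then $\cEnd_X(Q)\cong\Lambda_-$ by~(M2).

The right $\Lambda_-$-module $N$ is perfect. Indeed, regard $P_1$ and $P_2$ as $\Lambda_-$-modules. The cone of $\cHom_X(P_2,N)\otimes P_2\to N$ is killed by $\cHom_X(P_2,-)$, so it has the form $G'\otimes P_1$. Both $\cHom_X(P_2,N)$ and $G'$ are perfect on~$X$. Hence $N'=N\otimes_{\Lambda_-}Q$ is a perfect complex. Lemma~\ref{reglue} now embeds our chain into a chain of $r-1$ exceptional objects, at the cost of height~$5$.
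\end{proof}

\section{Resolution of a subscheme of a smooth variety}

\subsection{Divisors}

\begin{lemma}\label{divisor}
Let $X$ be a smooth quasiprojective variety, and let $H=H_1+\dots+H_m$ be a sum of smooth divisors, not necessarily distinct. There are a rational fibration $f:C\to X$ of height $1$ with one-dimensional fibers and an effective divisor $D\subset C$ such that
\begin{equation*}
f_*\cO_D=\cO_H,\qquad f_*\cO_D(D)=0.
\end{equation*}
In particular, $\cEnd_X(\cO_D)=\cO_H$.
\end{lemma}
\begin{proof}
Put $C_0=X\times\PP^1$ and $\Sigma_0=X\times\{0\}$. Let $C_i$ be the blowup of $C_{i-1}$ along $H_i\subset\Sigma_{i-1}\cong X$, and let $\Sigma_i\cong X$ be the strict transform of $\Sigma_{i-1}$. Each center is smooth of codimension $2$ and meets a fiber over $X$ in at most one point. So $C=C_m$ is smooth and has one-dimensional fibers over~$X$. Let $D$ be the sum of the total transforms of the $m$ exceptional divisors. Then the total transform of $\Sigma_0$ is $\Sigma_m+D$, and $D|_{\Sigma_m}=H$.

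If $E$ is the exceptional divisor of one of these blowups, then $\cO\to\cO(E)$ becomes an isomorphism after pushforward along that blowup. By the projection formula, $f_*\cO_C\to f_*\cO_C(D)$ is an isomorphism. Hence $f_*\cO_D(D)=0$.

Next consider the exact sequence
\begin{equation*}
0\to\cO_C(-\Sigma_m-D)\to\cO_C(-D)\to\cO_{\Sigma_m}(-H)\to0.
\end{equation*}
Its first term is the pullback of $\cO_{\PP^1}(-1)$, so it is killed by~$f_*$. Thus restriction to $\Sigma_m$ identifies the map $f_*\cO_C(-D)\to f_*\cO_C$ with $\cO_X(-H)\to\cO_X$. Hence $f_*\cO_D=\cO_H$. The last claim follows, because the local $\cExt$-sheaves of $\cO_D$ are $\cO_D$ and $\cO_D(D)$.
\end{proof}

\begin{prop}\label{removediv}
A chain of $r$ divisorial objects on $X$ embeds into a chain of $r$ exceptional objects on $X'$, for a rational fibration $X'\to X$ of height~$r$.
\end{prop}
\begin{proof}
Consider a chain in which each object is divisorial or exceptional and $\cEnd_X(P_1)=\cO_H$. We show that at the cost of height $1$ the first object can be replaced by an exceptional one, without changing the types of the others. By Lemma~\ref{rotate} the new object can then be moved to the end of the chain. Doing this $r$ times proves the proposition.

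After a birational pullback we may assume that the support of $H$ has simple normal crossings. Take $f:C\to X$ and $D$ from Lemma~\ref{divisor}, put $Q=\cO_D$, and use the notation of Lemma~\ref{reglue} with $s=1$. Replacing $P_i$ by $P_i[ia]$ with $a\gg0$, we may assume that $\Lambda_+$ has no cohomology in positive degrees. The same then holds for $f^*\Lambda_+$, so the standard truncation functors are defined on $f^*\Lambda_+$-modules.

The module $U=N\otimes_{\cO_H}Q$ is bounded above and has coherent cohomology, as one sees from a local free resolution of $N$ over~$\cO_H$. It need not be bounded below. However, by Lemma~\ref{divisor} and the projection formula, the complexes
\begin{equation*}
f_*U\cong N\qquad\text{and}\qquad f_*(U(D))=0
\end{equation*}
are bounded. Since the fibers of $f$ are one-dimensional, there are exact sequences
\begin{equation*}
0\to R^1f_*\cH^{i-1}(U)\to\cH^i(f_*U)\to R^0f_*\cH^i(U)\to0,
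\end{equation*}
and similarly for $U(D)$. So for $i\ll0$ both $\cH^i(U)$ and $\cH^i(U)(D)$ are killed by~$f_*$.

Now $Q^\vee$ is the complex $\cO_C\to\cO_C(D)$. It follows that $\cHom_X(Q,\tau^{<b}U)=0$ for $b\ll0$. Therefore $N'=\tau^{\ge b}U$ satisfies $\cHom_X(Q,N')\cong\cHom_X(Q,U)\cong N$ as bimodules. It is bounded and coherent on the smooth variety $C$, hence perfect. So Lemma~\ref{reglue} applies.
\end{proof}

\subsection{The Auslander chain}

\begin{prop}\label{auslander}
Let $X$ be a smooth quasiprojective variety. Let $\cA$ be an algebra on $X$ with coherent cohomology concentrated in degrees $[1-p,0]$, and assume $\cH^0(\cA)=\cO_H$ for an effective divisor~$H$. Then there is a chain of $p$ divisorial objects on $X$ containing an object $F$ with an isomorphism of complexes $\cEnd_X(F)\cong\cA$ which preserves the units.
\end{prop}
\begin{proof}
The tensor product takes $\bD^{\le-i}\times\bD^{\le-j}$ to $\bD^{\le-i-j}$. Hence the truncations $\cA^j=\tau^{\le-j}\cA$ form a filtered algebra. We have $\cA^j=\cA$ for $j\le0$ and $\cA^j=0$ for $j\ge p$. Put $\gr^j=\Cone(\cA^{j+1}\to\cA^j)=\cH^{-j}(\cA)[j]$.

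Consider the category of filtered right modules $N^\bullet=(\dots\to N^{j+1}\to N^j\to\cdots)$ over $\cA^\bullet$. It contains the free modules $R_i$, with $R_i^j=\cA^{j-i}$ and $\cHom_X(R_i,N^\bullet)=N^i$. The transition maps give morphisms $R_{i-1}\to R_i$. Put $\Delta_i=\Cone(R_{i-1}\to R_i)$. Then $\Delta_i^j=\gr^{j-i}$, and so
\begin{equation*}
\cHom_X(\Delta_i,\Delta_l)=\Cone(\gr^{i-l}\to\gr^{i-l-1})[-1].
\end{equation*}
This complex is perfect. It vanishes for $i<l$ and equals $\cO_H$ for $i=l$. Thus $(\Delta_{p-1},\dots,\Delta_0)$ is a chain of divisorial objects.

The object $F=\Cone(R_{-1}\to R_{p-1})$ is an iterated extension of these $\Delta_i$, so it belongs to the chain. We have $F^j=\Cone(\cA^{j+1}\to\cA^{j-p+1})$. In particular $F^{p-1}=\cA$ and $F^{-1}=0$. Therefore
\begin{equation*}
\cEnd_X(F)=\Cone(F^{p-1}\to F^{-1})[-1]=\cA.
\end{equation*}
The identity of $F$ corresponds to the image of the generator of $R_{p-1}$, which is the unit of~$\cA$.
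\end{proof}

\subsection{The resolution}

\begin{proof}[Proof of Theorem~\ref{emb}]
By~\cite{Hi} there is a projective birational morphism $\sigma:X_0\to M$, with $X_0$ smooth, such that the scheme-theoretic preimage of $Y$ is a divisor~$H$. The algebra $\cA=\sigma^*\cO_Y$ satisfies $\cH^0(\cA)=\cO_H$ and $\sigma_*\cA=\cO_Y$.

Locally on $M$ the sheaf $\cO_Y$ has a free resolution of length~$p$. The leftmost differential of its pullback is injective at the generic point of $X_0$, hence injective. So the cohomology of $\cA$ is concentrated in degrees $[1-p,0]$.

By Proposition~\ref{auslander}, some chain of $p$ divisorial objects on $X_0$ contains an object $F$ with $\cEnd_M(F)=\sigma_*\cA=\cO_Y$. By Proposition~\ref{removediv} and Corollary~\ref{merge}, this chain embeds into $\Perf(X)$ for a rational fibration $X\to X_0$ of height $p+5(p-1)=6p-5$. It remains to apply Lemma~\ref{endres} to the image of~$F$.
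\end{proof}

\subsection{Complete intersections}

\begin{proof}[Proof of Theorem~\ref{sharp}(1)]
Let $Y\ne\varnothing$ be the zero scheme of a regular section $s$ of a bundle $V$ of rank~$c$. On $g:\PP(V)\to M$ consider the Euler sequence
\begin{equation*}
0\to\Omega^1_g(1)\to g^*V\to\cO(1)\to0.
\end{equation*}
Let $H$ be the divisor on which the image of $s$ in $\cO(1)$ vanishes. On $H$ the section $s$ lifts to the bundle $\Omega^1_g(1)$ of rank $c-1$. The zero scheme of the lift is $Z=g^{-1}(Y)$. It has codimension $c-1$ in the Cohen--Macaulay scheme $H$, so the lift is a regular section. Hence $\cO_Z$ is perfect on $H$, and $\cExt^i_H(\cO_Z,\cO_Z)=\Omega^i_g(i)|_Z$. The bundles $\Omega^i(i)$ on $\PP^{c-1}$ are acyclic for $i>0$. So the object $\cO_Z\in\Perf(H)$ satisfies $\cEnd_M(\cO_Z)=\cO_Y$.

Theorem~\ref{emb} with $p=1$, applied to $H\subset\PP(V)$, gives a $\PP(V)$-linear embedding $\Perf(H)\to\Perf(X)$ with $\dim X=(n+c-1)+1$. Apply Lemma~\ref{endres} to the image of~$\cO_Z$.
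\end{proof}

\section{A commutative resolution of a scheme}

\subsection{An acyclic form of Chow's lemma}

In this section $\PP$, $\PP'$, $\PP''$ denote products of projective spaces, and $\rho$ denotes any projection to~$Y$. We call a closed subscheme $T\subset Y\times\PP$ {\sf thin} if $T\to\PP$ is quasifinite. A thin subscheme is proper over $Y$, and it is quasiprojective by Zariski's main theorem.

We use two known facts. The first is Chow's lemma in the form of~\cite[5.7.14]{RG}: there is an ideal $I\subset\cO_Y$ with nowhere dense zero locus whose blowup is quasiprojective. The second says that for any blowup $g:Y'\to Y$ of an ideal $I$,
\begin{equation}\label{serre}
I^j\xrightarrow{\ \sim\ }g_*(I^j\cO_{Y'})\qquad\text{for }j\gg0,
\end{equation}
see~\cite[Lemma~6.3]{KL}.

\begin{prop}\label{chow}
Let $Y$ be a scheme of dimension at most $d$, and let $T\subset Y\times\PP$ be thin. There exist $\PP'$ with $\dim\PP'\le d(d+3)/2$, a $\kk$-point $o\in\PP'$, and a thin subscheme $W\subset Y\times(\PP\times\PP')$ containing $T\times o$, such that $\cO_Y\to\rho_*\cO_W$ is an isomorphism.
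\end{prop}
\begin{proof}
We use induction on~$d$. For $d=0$ take $W=Y\times\PP$.

Let $d>0$. Choose $I$ as in Chow's lemma, let $Y'$ be its blowup, and choose a quasifinite morphism $Y'\to\PP^d$. Let $T'\subset Y'\times\PP$ be the strict transform of $T$, that is, the blowup of $I\cO_T$. The schemes $T\times\PP^d$, $Y'\times\PP$ and $T'$ are finite over $A=Y\times\PP\times\PP^d$. We regard their structure sheaves as coherent $\cO_A$-algebras and put
\begin{equation*}
\cF=\cO_{T\times\PP^d}\oplus\cO_{Y'\times\PP},\qquad \cB=\Ker(\cF\to\cO_{T'}),
\end{equation*}
where the map is the difference of the two restrictions.

Let $\cO_{W_1}$ be the image of $\cO_A\to\cB$. The subscheme $W_1\subset A$ is the union of $T\times\PP^d$ and the image of $Y'\times\PP$, so it is thin. Away from the zero locus of $I$, the schemes $T\times\PP^d$ and $Y'\times\PP$ are closed subschemes of $A$ with intersection~$T'$. Hence $\cO_{W_1}=\cB$ there, and $\cB/\cO_{W_1}$ is killed by a power of~$I$.

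By the Artin--Rees lemma, for $j\gg0$ the sheaf $\cJ=\cB\cap I^j\cF$ is contained in $\cO_{W_1}$. It is an ideal containing $I^j\cO_{W_1}$, and it fits into an exact sequence
\begin{equation*}
0\to\cJ\to I^j\cO_{T\times\PP^d}\oplus I^j\cO_{Y'\times\PP}\to I^j\cO_{T'}\to0.
\end{equation*}
Apply $\rho_*$. By~\eqref{serre} for $T'\to T$, the first summand of the middle term then maps isomorphically onto the last term. By~\eqref{serre} for $Y'\to Y$, the second summand becomes~$I^j$. Hence for $j\gg0$ the natural map
\begin{equation}\label{ij}
I^j\to\rho_*\cJ
\end{equation}
is an isomorphism.

Let $S\subset Y$ and $Z\subset W_1$ be defined by $I^j$ and $\cJ$. Then $\dim S<d$, and $Z$ is a thin subscheme of $S\times(\PP\times\PP^d)$. By induction there is a thin $W_2\subset S\times(\PP\times\PP^d\times\PP'')$ which contains $Z\times o''$ and satisfies $\rho_*\cO_{W_2}=\cO_S$. We join $W_1$ to $W_2$ by a cylinder. In $A\times\PP''\times\PP^1$ put
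\begin{equation*}
W_3=(Z\times o''\times\PP^1)\cup(W_2\times\infty),\qquad W=(W_1\times o''\times0)\cup W_3.
\end{equation*}
In each union the two pieces intersect in a copy of~$Z$. This gives exact sequences
\begin{equation*}
0\to\cO_Z\boxtimes\cO_{\PP^1}(-1)\to\cO_{W_3}\to\cO_{W_2}\to0,\qquad
0\to\cJ\to\cO_W\to\cO_{W_3}\to0.
\end{equation*}
The first shows that $\rho_*\cO_{W_3}=\cO_S$. Compare the second with $0\to I^j\to\cO_Y\to\cO_S\to0$. By~\eqref{ij} we get $\rho_*\cO_W=\cO_Y$.

Finally, put $\PP'=\PP^d\times\PP''\times\PP^1$. The scheme $W$ is a union of thin subschemes, and it contains $T\times\PP^d\times o''\times0$. Moreover $\dim\PP'\le d+1+(d-1)(d+2)/2=d(d+3)/2$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume first that $Y\ne\varnothing$ is locally closed in a projective space, which we may take of dimension greater than $2e+1$. Let $\bar Y$ be its closure. The secant variety of $\bar Y$ has dimension at most $2d+1$. The union of the embedded tangent spaces of $Y$ has dimension at most $d+e$. Both numbers are at most $2e+1$. So a general linear projection to $\PP^{2e+1}$ is finite and universally injective on $\bar Y$, and unramified on~$Y$. It identifies $Y$ with a closed subscheme of the complement $M$ of the image of $\bar Y\setminus Y$.

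Apply Theorem~\ref{emb} with $p\le n=2e+1$. We get a commutative resolution by a rational variety $X$ of dimension at most $7n-5=14e+2$. If $Y$ is proper, then $M=\PP^{2e+1}$ and $X$ is projective.

For general $Y$, apply Proposition~\ref{chow} with $T$ empty and $\PP$ a point. We get a quasiprojective scheme $W\subset Y\times\PP'$ of embedding dimension at most $e+d(d+3)/2$. It is projective if $Y$ is proper. By the projection formula, $\rho^*:\bD(Y)\to\bD(W)$ is fully faithful. Its adjoint $\rho_*$ commutes with direct sums and preserves bounded coherent complexes. Composing $\rho^*$ with the resolution of $W$ constructed above, we obtain the required resolution of~$Y$.
\end{proof}

\section{The lower bound}

In this section we prove Theorem~\ref{sharp}(2). Put
\begin{gather*}
R=\kk[x_1,\dots,x_c],\qquad A=R/(x_1^{2c},\dots,x_c^{2c}),\\
d=n-c,\qquad Y=\PP^d\times\Spec A,\qquad t=d+2c-2.
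\end{gather*}
We must show that $Y$ has no commutative resolution of dimension at most $t+1$.

\subsection{A generic class}

Let $K$ be the function field of $\bbA^t$. For a $\kk$-linear enhanced category $\cT$, let $\cT_K$ be the category of objects of $\cT$ with an action of~$K$. For example, $\bD(X)_K=\bD(X_K)$. The self-extensions of $U$ in $\cT_K$ are the Hochschild cohomology groups $\HH^\bullet(K,\RHom_\cT(U,U))$.

The ring $K\otimes_\kk K$ is a localization of $\kk[\bbA^t]\otimes_\kk K$, and $K$ is its quotient by a regular sequence of length~$t$. Hence $\HH^t(K,K)=\Ext^t_{K\otimes K}(K,K)\cong K$. Fix a generator~$\kappa$. The action map $K\to\RHom_\cT(U,U)$ takes $\kappa$ to a morphism
\begin{equation*}
\kappa_U:U\to U[t]
\end{equation*}
in $\cT_K$. By construction, these morphisms are preserved by all enhanced $\kk$-linear functors. For $U\in\bD(X_K)$ one can also write $\kappa_U=\kappa\otimes_KU$, so $\kappa_U$ is natural in~$U$.

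Let $\eta\in\bbA^t_K$ be the tautological $K$-point. Then $\kappa_{\cO_\eta}$ is the restriction of $\kappa$ along the above localization, so
\begin{equation}\label{eta}
\kappa_{\cO_\eta}\ne0.
\end{equation}

\subsection{Vanishing}

\begin{lemma}\label{vanish}
Assume that $Y$ has a commutative resolution $\bD(X)$ with $\dim X\le t+1$. Let $\cM\in\bD^b(\coh Y_K)$. Then $\xi\circ\kappa_\cM=0$ for all $\xi\in\Ext^j(\cM,\cM)$ with $j\gg0$.
\end{lemma}
\begin{proof}
The functors $\pi^*$ and $\pi_*$ induce adjoint functors between $\bD(Y_K)$ and $\bD(X_K)$, and still $\pi_*\pi^*\cong\id$. Let $G=\bigoplus_{i=0}^d\cO(i)$ be Beilinson's tilting bundle on~$Y_K$. The complex $\pi^*G$ is perfect, because $\pi_*$ commutes with direct sums.

This has two consequences. First, $\cM$ is isomorphic to a bounded above complex of finite sums of summands of~$G$. So $U=\pi^*\cM$ is bounded above and has coherent cohomology. Second, we have $\pi_*(-)\cong\RHom(\pi^*G,-)\otimes_{\End G}G$. So $\pi_*$ takes $\bD^{\le a}$ to $\bD^{\le a+b}$ for a constant~$b$.

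Consider the triangle
\begin{equation*}
\tau^{\le a}U\xrightarrow{\ i\ }U\xrightarrow{\ q\ }U'\xrightarrow{\ \partial\ }(\tau^{\le a}U)[1],\qquad U'=\tau^{>a}U.
\end{equation*}
Since $\pi_*U\cong\cM$ is bounded, we can choose $a\ll0$ with $\pi_*(i)=0$. The functor $\pi_*$ is bijective on $\Hom(U,U[t])$. Hence every morphism $U\to U[t]$ which factors through $i[t]$ is zero.

The complex $U'$ is perfect, with cohomology in degrees $\ge a+1$. The complex $(\tau^{\le a}U)[t+1]$ has cohomology in degrees $\le a-t-1$. On the smooth scheme $X_K$, the groups $\Ext^l$ between coherent sheaves vanish for $l\ge t+2>\dim X$. Therefore $\partial[t]\circ\kappa_{U'}=0$, and so $\kappa_{U'}=q[t]\circ\alpha$ for some $\alpha:U'\to U[t]$.

By naturality of $\kappa$ we have $q[t]\circ(\kappa_U-\alpha\circ q)=0$. So this difference factors through $i[t]$, and hence $\kappa_U=\alpha\circ q$. Finally, $\Hom(U',U[t+j])=0$ for $j\gg0$, because $U'$ is perfect and $U$ is bounded above. For such $j$ we get $\pi^*(\xi\circ\kappa_\cM)=\pi^*(\xi)\circ\alpha\circ q=0$. As $\pi^*$ is faithful, the lemma follows.
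\end{proof}

\subsection{Nonvanishing}

\begin{lemma}\label{nonvanish}
There exist $\cM\in\bD^b(\coh Y_K)$ and $\chi\in\Ext^2(\cM,\cM)$ such that $\chi^j\circ\kappa_\cM\ne0$ for all $j\ge0$.
\end{lemma}
\begin{proof}
Write $\bbA^t=\bbA^d\times\bbA^{c-1}\times\bbA^{c-1}$, with coordinates $z,\mu,\lambda$. We denote the same functions by $\bar z,\bar\mu,\bar\lambda$ when they are regarded as elements of~$K$.

We first construct an enhanced $\kk$-linear functor $\Theta:\bD(Y)\to\bD(\bbA^t)$. Let $E$ be the exterior algebra on generators $\epsilon_1,\dots,\epsilon_c$ of degree $-1$. The Koszul DG-algebra $\cK=R\otimes E$, with $d\epsilon_i=x_i^{2c}$, is quasiisomorphic to~$A$. Let $\cL$ be the Koszul DG-algebra over $R[\mu]$ with generators $\zeta_1,\dots,\zeta_c$ and
\begin{equation*}
d\zeta_i=x_i-\mu_ix_c\quad(i<c),\qquad d\zeta_c=x_c^c.
\end{equation*}
Each $x_i^c$ is a boundary in~$\cL$. So there are elements $h_i\in x_i^c\cL^{-1}$ with $dh_i=x_i^{2c}$. The rule $\epsilon_i\mapsto\epsilon_i-h_i$ defines a homomorphism of DG-algebras $E\to\cK\otimes_R\cL$. We let $\Theta$ be the composition of the following functors:
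\begin{itemize}
\item restriction to $\bbA^d\times\Spec A$, which gives a DG-module over $\cK[z]$;
\item the functor $-\otimes_R\cL$, which gives a DG-module over $E[z,\mu]$;
\item the Koszul duality functor $\RHom_E(\kk,-)$, which gives a DG-module over $\kk[z,\mu,\chi_1,\dots,\chi_c]$ with $\deg\chi_i=2$;
\item inversion of $\chi_c$ and restriction of scalars to $\kk[z,\mu,\lambda]$, where $\lambda_i=\chi_i/\chi_c$.
\end{itemize}

Koszul duality identifies the thick subcategory of $\bD(E\otimes K)$ generated by $K$ with the category of perfect DG-modules over $K[\chi_1,\dots,\chi_c]$. Let $N$ be a finite-dimensional DG-module corresponding to
\begin{equation*}
\bar N=K[\chi_1,\dots,\chi_c]/(\chi_i-\bar\lambda_i\chi_c)_{i<c}.
\end{equation*}
Let $B=K[x_c]/(x_c^c)$, with $x_i$ acting as $\bar\mu_ix_c$ for $i<c$. All the $x_i^c$ annihilate~$B$. So $B\otimes_KN$ is a DG-module over $\cK\otimes K$, with $R$ acting on the first factor and $E$ on the second. Put
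\begin{equation*}
\cM=\cO_{\bar z}\boxtimes(B\otimes_KN),
\end{equation*}
and let $\chi:\cM\to\cM[2]$ be induced by multiplication by $\chi_c$ on~$\bar N$.

The elements $h_i$ act by zero on $B\otimes_R\cL$. Hence on $(B\otimes_KN)\otimes_R\cL$ the algebra $E$ acts through $N$ only, and
\begin{equation*}
\Theta(\cM)\cong\cO_{\bar z}\boxtimes(B\otimes_R\cL)\boxtimes\bar N[\chi_c^{-1}].
\end{equation*}
The morphism $\Theta(\chi)$ is invertible, and the last factor is $\bigoplus_{j\in\mathbb Z}\cO_{\bar\lambda}[2j]$.

Give the $x_i$ and $\zeta_1,\dots,\zeta_{c-1}$ weight $1$, and give $\zeta_c$ weight~$c$. The complex of $K[\mu]$-modules $B\otimes_R\cL$ is the direct sum of its weight components. The component of weight $c-1$ has the basis $x_c^{c-1-|J|}\zeta_J$, where $J\subset\{1,\dots,c-1\}$. It is the Koszul complex of the sequence $\bar\mu_i-\mu_i$, so it is quasiisomorphic to $\cO_{\bar\mu}$.

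Thus $\cO_\eta=\cO_{\bar z}\boxtimes\cO_{\bar\mu}\boxtimes\cO_{\bar\lambda}$ is a direct summand of $\Theta(\cM)$. By~\eqref{eta} we get $\kappa_{\Theta(\cM)}\ne0$. Therefore $\Theta(\chi^j\circ\kappa_\cM)=\Theta(\chi)^j\circ\kappa_{\Theta(\cM)}\ne0$.
\end{proof}

By Lemmas~\ref{vanish} and~\ref{nonvanish}, every commutative resolution of $Y$ has dimension at least $t+2=n+c$. This completes the proof of Theorem~\ref{sharp}.

\end{document}
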